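\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}
\usepackage{fullpage}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dtv}{d_{\textsc{tv}}}
\newcommand{\ts}{t_\star}
\newcommand{\poi}{\mathrm{Poi}}
\newcommand{\bin}{\mathrm{Bin}}

\title{Random Schreier graphs exhibit cutoff\\ from every starting point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1985, Aldous and Diaconis predicted that the random walk on any large finite group reaches equilibrium abruptly, provided its generators are chosen at random and are neither too few nor too many. This was recently confirmed by Zhu. Many natural chains, however, live on a set on which a group acts, rather than on the group itself. The group may then be exponentially larger than the state space, and the starting points are no longer equivalent. We show that the prediction holds for \emph{every transitive action}: on $n$ points, the walk driven by $k$ uniform group elements exhibits cutoff with high probability whenever $(1+\delta)\log_2 n\le k\le n^{o(1)}$, and it does so at the same time from \emph{all} starting points. Both ends of this range are optimal. For doubly transitive actions, the cutoff time is $\log n/\log k$. The graph may be directed or undirected, and time may be discrete or continuous.
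\end{abstract}

\section{Introduction}

A Markov chain exhibits a cutoff when it stays far from equilibrium until a certain time, and is close to equilibrium very shortly afterwards. One way of asking how common this behavior is consists in drawing the chain at random. We do so here for the chains that arise from group actions. General background on mixing times can be found in the book \cite{LP}.

\subsection{Random walks with random generators}

Let $G$ be a finite group acting transitively, on the right, on a set $\cX$ of size $n$. Let $Z=(Z_1,\ldots,Z_k)$ consist of independent uniform elements of $G$. The associated \emph{random Schreier graph} has an edge from $x$ to $xZ_i$ for each $x\in\cX$ and each $i\in[k]$. Simple random walk on it has transition matrix
\[
K(x,y) \ := \ \frac{1}{k|\Sigma|}\sum_{i=1}^k\sum_{\sigma\in\Sigma}\one\{xZ_i^\sigma=y\},
\]
where $\Sigma=\{1\}$ in the \emph{directed} case and $\Sigma=\{-1,1\}$ in the \emph{undirected} case. Everything below applies to both. Since $K$ is doubly stochastic, the uniform law $\pi$ on $\cX$ is stationary. We write $P_t:=e^{t(K-\mathrm{Id})}$ for the heat kernel, and set
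\[
d_x(t) \ := \ \dtv\left(P_t(x,\cdot),\pi\right).
\]
This is a random, non-increasing function of $t$. Conjugating all the generators by a fixed element of $G$ shows that its law does not depend on $x$. We may therefore define a deterministic time scale by
\[
\ts \ := \ \inf\left\{t\ge 0\colon \EE[d_x(t)]\le 1/2\right\}.
\]
We shall consider sequences of triples $(G,\cX,k)$ along which $n\to\infty$, and we keep the index implicit. The notation $a\ll b$ means $a=o(b)$.

\begin{definition}[Cutoff from every starting point]\label{def:cutoff}
The walk exhibits cutoff from every starting point if, for each fixed $\varepsilon\in(0,1)$,
\[
\min_{x\in\cX}d_x\left((1-\varepsilon)\ts\right)\ \xrightarrow[n\to\infty]{\PP}\ 1
\qquad\textrm{and}\qquad
\max_{x\in\cX}d_x\left((1+\varepsilon)\ts\right)\ \xrightarrow[n\to\infty]{\PP}\ 0.
\]
\end{definition}

This implies cutoff in the usual worst-case sense. It also says that one can neither speed up nor slow down mixing, to first order, by choosing the initial state after inspecting the graph.

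\subsection{The Aldous--Diaconis conjecture}

When $G$ acts on itself by multiplication, the model is known as a \emph{random Cayley graph}. D.~Aldous and P.~Diaconis \cite{AD} conjectured that it exhibits cutoff for every group, provided that $k\gg\log|G|$ and $\log k\ll\log|G|$. Their question gave rise to a long line of work, which treated super-polylogarithmic degrees and Abelian groups \cite{H,DH,R,HOT}, and then various nilpotent and virtually Abelian groups \cite{HOTmat,HH,HR}. The general case was settled only this year, by H.~Zhu.

\begin{theorem}[Random Cayley graphs \cite{Zhu}]\label{th:zhu}
If $k\ge 2^{14}\log|G|$ and $\log k\ll\log|G|$, then the random walk on the random Cayley graph of $G$ exhibits cutoff with high probability.
\end{theorem}

The proof bounds the variance of the information content of the walk. Together with the expansion of random Cayley graphs, discovered by N.~Alon and Y.~Roichman \cite{AR}, this yields cutoff through the entropic concentration principle of J.~Salez \cite{S}.

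The Alon--Roichman theorem is known to hold for all transitive actions, with a number of generators that is logarithmic in $n$ rather than in $|G|$ \cite{CM,Sab}. It is natural to ask whether the same is true of cutoff. We do not know of a place where this question is explicitly recorded, and positive answers seem to be available only in special situations. These include random regular graphs and digraphs \cite{LS,BCS}, which are close relatives of the natural action of the symmetric group, and bounded-degree Schreier graphs whose spectrum is governed by that of an infinite cover \cite{BL}.

Theorem \ref{th:zhu} does not answer the question. To begin with, cutoff is not inherited by quotient chains, and $\log|G|$ can be much larger than $\log n$: the automorphism group of a binary tree with $n$ leaves has order $2^{n-1}$. More seriously, a Schreier graph need not be vertex-transitive, so one has to rule out exceptional starting points. Such points do exist in other random models. On the giant component of a sparse Erd\H{o}s--R\'enyi graph, for instance, they even change the order of magnitude of the mixing time (see \cite{BLPS}). A variance estimate bounds the proportion of exceptional points by a negative power of $\log n$, whereas a union bound would require $o(1/n)$.

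\subsection{Main result}

We prove that there are no exceptional starting points, whatever the action.

\begin{theorem}[Universality over all actions]\label{th:main}
Consider any sequence of transitive actions on $n\to\infty$ points, and suppose that the number $k$ of generators satisfies:
\begin{enumerate}
\item[A1.] Enough generators: $k\ge(1+\delta)\log_2 n$, for some fixed $\delta>0$.
\item[A2.] Not too many: $\log k\ll\log n$.
\end{enumerate}
Then the walk exhibits cutoff from every starting point. The same holds in discrete time, that is, with $K^{\lfloor t\rfloor}$ in place of $P_t$ in Definition \ref{def:cutoff} and with the same value of $\ts$.
\end{theorem}

\begin{remark}[Optimality]
The constant in A1 cannot be lowered, because the Cayley graph of $(\mathbb Z/2\mathbb Z)^d$ is disconnected when $k<d=\log_2 n$. If $k\ge n^c$ for a fixed $c>0$, then $\ts$ is bounded (by Lemmas \ref{lm:gap} and \ref{lm:smooth} below). The continuous-time walk then has a non-vanishing probability of not having moved by time $2\ts$, so there is no cutoff.
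\end{remark}

The time $\ts$ is not determined by $n$ and $k$, even for Cayley graphs \cite{HOTmat}, and we do not compute it in general. We can do so when the action is \emph{doubly transitive}, meaning that it is transitive on ordered pairs of distinct points. Examples include affine maps on a finite field and M\"obius maps on a finite projective line. The walk then mixes as fast as its degree allows.

\begin{corollary}[Doubly transitive actions]\label{co:double}
Under A1--A2, the walk associated with any doubly transitive action exhibits cutoff from every starting point at time $\ts\sim\log n/\log k$.
\end{corollary}

Our concentration estimate also shows that generators which fail to produce a cutoff are extremely rare. As far as we know, this is new even for Cayley graphs.

\begin{theorem}[Probability of failure]\label{th:rare}
For each $\varepsilon\in(0,1/2)$, there is $c>0$ depending only on $\varepsilon$ with the following property. Along any sequence of transitive actions with $k\gg\log n\gg(\log k)^3$, we have for all large enough $n$ and every $o\in\cX$,
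\begin{equation}\label{eq:sharp}
d_o\left((1-\varepsilon)\ts\right)\ \ge\ 1-\varepsilon
\qquad\textrm{and}\qquad
d_o\left((1+\varepsilon)\ts\right)\ \le\ \varepsilon
\end{equation}
with probability at least $1-\exp\left(-ck/\log^2k\right)$.
\end{theorem}

As a consequence, a single random generating set works for all large actions of a group at the same time, including actions chosen after seeing the generators.

\begin{corollary}[All actions at once]\label{co:all}
Fix $\alpha>2$ and $\varepsilon\in(0,1/2)$. Let $|G|\to\infty$ and $k=\lceil(\log|G|)^\alpha\rceil$. With high probability, \eqref{eq:sharp} holds simultaneously for all transitive actions of $G$ with $\log n\ge(\log k)^4$, each with its own $\ts$, and for all starting points.
\end{corollary}

The proof of Theorem \ref{th:main} has two parts. The first shows that the information content is concentrated from a fixed starting point. It uses Zhu's change of variables \cite{Zhu}, in which a generator that occurs only once is traded for the position of the walk just after that occurrence (a similar randomization of partial products appears in cryptography \cite{Kil}). We apply it to many walks at once, and we replace the Efron--Stein inequality by reverse hypercontractivity to obtain exponential tails.

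When $k$ is of order $\log n$, these tails are still too weak for a union bound over $\cX$. The second part, which is the main novelty, gets around this. Early in its trajectory, the walk uses a generator that it will never use again. That generator can be hidden in a reserve of unused ones, whose removal barely affects the information content. The reserve is independent of the rest of the trajectory, and it is large enough to send \emph{every} vertex to a typical place.

Both parts need generators that occur only once, so they say nothing when $k$ is much smaller than $\log n$. This leaves the following problem open.

\begin{question}[Fewer generators]
Can A1 be replaced by the assumptions that $k\to\infty$ and that the random Schreier graph is an expander with high probability?
\end{question}

\section{Proof}

We write $\bP_x$ for the law of the continuous-time walk $(X_t)_{t\ge0}$ started at $x$, conditionally on $Z$. The walk is constructed from independent Poisson clocks $N=(N_1,\ldots,N_k)$ of rate $1/k$. Each ring carries an independent uniform sign $\sigma\in\Sigma$, and a ring of $N_i$ multiplies the position by $Z_i^\sigma$. The ordered product of these factors over a time interval $A$ is denoted by $W_A$, so that $X_t=X_0W_{(0,t]}$. Our main object is the log-density
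\[
f_t(x,y)\ :=\ \log\left(nP_t(x,y)\right).
\]
Finally, $\lambda$ denotes the operator norm of $K$ on the mean-zero subspace of $L^2(\pi)$.

We start with the Alon--Roichman theorem for actions, in a form that is essentially contained in \cite{CM,Sab}. Set $\varphi(r):=\frac{1+r}2\log(1+r)+\frac{1-r}2\log(1-r)$. This function increases from $0$ to $\log 2$ on $[0,1]$, and satisfies $\varphi(r)\ge r^2/2$.

\begin{lemma}[Expansion]\label{lm:gap}
For $r\in(0,1)$, we have $\PP(\lambda\ge r)\le 2ne^{-k\varphi(r)}$. In particular, under A1 there is $c\in(0,1]$ depending only on $\delta$ such that, with high probability,
\[
\lambda\ \le\ e^{-\gamma},\qquad\textrm{where}\qquad \gamma\ :=\ c\log\frac{k}{\log n}.
\]
\end{lemma}

\begin{proof}
We use the matrix Chernoff bound (\cite{AW}, or \cite[Theorem 5.1]{T}): if $H_1,\ldots,H_k$ are independent, centered, self-adjoint matrices of dimension $d$ and norm at most $1$, then the top eigenvalue of their average is at least $r$ with probability at most $de^{-k\varphi(r)}$. Let $A_i$ be the isometry by which $Z_i$ acts on mean-zero functions. It is centered, by transitivity. Take $H_i=\left(\begin{smallmatrix}0&A_i\\A_i^*&0\end{smallmatrix}\right)$. The top eigenvalue of the average is then $\|\frac1k\sum_iA_i\|$, which is at least $\lambda$ in both the directed and the undirected case. This proves the first claim.

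For the second, choose $r$ so that $k\varphi(r)=(1+\delta/2)\log n$. By A1, such an $r$ exists and is bounded away from $1$. Moreover $r^2\le(2+\delta)\log n/k$. These two facts give $r\le e^{-\gamma}$ for $c$ small enough.
\end{proof}

Note that $\gamma$ is bounded away from $0$ under A1, and that $\gamma\le\log k$. Expansion is used through the following standard estimate.

\begin{lemma}[Smoothing]\label{lm:smooth}
Let $\mu=\nu+\nu'$ be a probability measure on $\cX$, where $0\le\nu\le e^a\pi$, and where $\nu'\ge0$ has mass at most $\varepsilon$. Then, for any integer $j\ge0$ and any $h>0$,
\[
\dtv(\mu K^j,\pi)\ \le\ \varepsilon+e^{a/2}\lambda^j
\qquad\textrm{and}\qquad
\dtv(\mu P_h,\pi)\ \le\ \varepsilon+e^{a/2}\lambda^{h/2}+\frac4h.
\]
\end{lemma}

\begin{proof}
The density $\nu/\pi$ has $L^2(\pi)$-norm at most $e^{a/2}$. Hence $\|\nu K^j-\nu(\cX)\pi\|_1\le e^{a/2}\lambda^j$, while $\|\nu'K^j-\nu'(\cX)\pi\|_1\le2\varepsilon$. This gives the first bound. The second follows by averaging over $j\sim\poi(h)$, since $\PP(\poi(h)<h/2)\le4/h$.
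\end{proof}

This already gives rough bounds on the cutoff time.

\begin{lemma}[Location of $\ts$]\label{lm:ts}
Under A1--A2, for large $n$ we have $\EE[d_x(\ts)]=1/2$ and
\[
\frac{\log n}{4\log(2k+1)}\ \le\ \ts\ \le\ \frac{2\log n}{\gamma}.
\]
In particular, $\ts\to\infty$, $\ts=O(\log n)=O(k)$, and $\log k=O(\gamma\,\ts^{1/3})$.
\end{lemma}

\begin{proof}
Both bounds diverge, by A2. Call the lower one $t$. With probability $1-o(1)$, the walk makes at most $2t$ jumps by time $t$, and so lies in a set of size at most $(2k+1)^{2t}=\sqrt n$. Thus $d_x(t)\to1$. For the upper bound, apply Lemma \ref{lm:smooth} with $\nu=\delta_x$, $a=\log n$ and $h=2\log n/\gamma$, together with Lemma \ref{lm:gap}. The equality $\EE[d_x(\ts)]=1/2$ follows by continuity.

It remains to check the last estimate. If $\log k\le(\log n)^{1/4}$, then $\ts$ is at least of order $(\log n)^{3/4}$, so $\log k=O(\ts^{1/3})$. Otherwise $\log(k/\log n)\sim\log k$, so $\log k=O(\gamma)$.
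\end{proof}

The next lemma is a version of the entropic concentration principle of \cite{S} that allows for a burn-in period of length $T$. If the log-density is concentrated, then the walk is either far from equilibrium or about to reach it.

\begin{lemma}[Dichotomy]\label{lm:dichotomy}
Fix $Z$ and $x$, and suppose that $\bP_x\left(|f_t(X_T,X_{T+t})-m|>u\right)\le\varepsilon$ for some $T,t,u\ge0$ and $m\in\mathbb R$. Then, for any integer $j\ge0$ and any $h>0$,
\begin{align}
d_x(t)\ &\ge\ 1-\varepsilon-\frac{T}{j+1}-(2k+1)^je^{u-m},\label{eq:far}\\
d_x(T+t+h)\ &\le\ \varepsilon+e^{(m+u)/2}\lambda^{h/2}+\frac4h.\label{eq:close}
\end{align}
\end{lemma}

\begin{proof}
Let $A$ be the set of $z$ such that $f_t(y,z)\ge m-u$ for some $y$ reachable from $x$ in at most $j$ steps. Then $\pi(A)\le(2k+1)^je^{u-m}$, whereas $P_{T+t}(x,A)\ge1-\varepsilon-\PP(\poi(T)>j)$. Since $d_x(t)\ge d_x(T+t)$, this proves \eqref{eq:far}. For \eqref{eq:close}, apply Lemma \ref{lm:smooth} to $\mu=P_{T+t}(x,\cdot)$, with $a=m+u$ and
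\[
\nu(z)\ =\ \sum_{y\in\cX}P_T(x,y)P_t(y,z)\one\{f_t(y,z)\le m+u\}.\qedhere
\]
\end{proof}

We now turn to concentration. Let $\xi=(\xi_1,\ldots,\xi_k)$ have i.i.d.\ coordinates. An \emph{$\eta$-resampling} of $\xi$ is obtained by replacing each coordinate with a fresh copy, independently with probability $\eta$. We shall use the following inequality of E.~Mossel, K.~Oleszkiewicz and A.~Sen \cite[Corollary 1.9 and Theorem 1.14]{MOS}. It is stated there for finite spaces. The general case follows by approximating $A$ and $B$ with finite unions of product sets.

\begin{lemma}[Reverse hypercontractivity]\label{lm:rhc}
If $\xi'$ is an $\eta$-resampling of $\xi$, then for all measurable sets $A,B$,
\[
\PP(\xi\in A,\ \xi'\in B)\ \ge\ \left(\PP(\xi\in A)\,\PP(\xi\in B)\right)^{2/\eta}.
\]
\end{lemma}

\begin{lemma}[Concentration from a fixed starting point]\label{lm:conc}
For each $\kappa\ge1$, there are constants $C,\eta_0>0$ with the following property. If $k\ge2$ and $1\le t\le\kappa k$, then there is a deterministic number $m$ such that for all $o\in\cX$, $\eta\in(0,\eta_0]$ and $\varepsilon\in(0,1)$,
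\[
\PP\Big(\bP_o\left(|f_t(o,X_t)-m|>C\eta t\log k\right)>2\varepsilon\Big)\ \le\ 8\,\varepsilon^{-\lceil k/t\rceil}\,e^{-\eta^2k/2}.
\]
\end{lemma}

\begin{proof}
All constants in this proof depend only on $\kappa$. By conjugation, it is enough to treat one value of $o$. We take $\eta_0\le1/2$, and we assume that $\eta k\ge1$, since the bound is trivial otherwise.

Set $\ell:=\lceil k/t\rceil\le k$. We run the clocks on $(0,\ell t]$, which we divide into $\ell$ consecutive \emph{periods} of length $t$. Each clock rings on average $s:=\ell t/k\in[1,\kappa+1]$ times. Let $W_j$ be the product over the $j$-th period. Given $Z$, the points $oW_1,\ldots,oW_\ell$ are independent with law $P_t(o,\cdot)$. We will prove concentration for
\[
F\ :=\ \sum_{j=1}^\ell f_t(o,oW_j).
\]

\emph{Step 1: independent coordinates.} Call $i\in[k]$ a \emph{singleton} if $N_i$ rings exactly once in $(0,\ell t]$. In that case, let $U_i$ be the product from the beginning of the period containing this ring, up to and including the ring. Otherwise, let $U_i:=Z_i$. For fixed $N$, the map $Z\mapsto U$ is a bijection of $G^k$, because the values of the singletons can be recovered one by one in chronological order. Hence $U$ is uniform and independent of $N$. The pairs $\xi_i:=(N_i,U_i)$ are therefore i.i.d., and $F$ is a function of $\xi$.

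We realize an $\eta$-resampling of $\xi$ as follows. Let $J\subseteq[k]$ contain each index independently with probability $\eta$. Let $N'$ be obtained from $N$ by refreshing the clocks in $J$, and let $R$ be an independent uniform element of $G^k$. Call \emph{anchors} the singletons outside $J$; they are the same for $N$ and $N'$. Set $Z'_i:=R_i$ for $i\in J$, and $Z_i':=Z_i$ if $i\notin J$ is not an anchor. For the anchors, choose $Z'_i$ in chronological order so that $U_i'=U_i$, where $U'$ is computed from $(N',Z')$.

By construction, $U_i'=U_i$ for all $i\notin J$. Given $(N,N',J,Z)$, the map $(R_i)_{i\in J}\mapsto(U_i')_{i\in J}$ is injective, because $(N',U')$ determines $Z'$. It is thus a bijection, and $(U'_i)_{i\in J}$ is conditionally uniform. So $\xi':=(N',U')$ is an $\eta$-resampling of $\xi$. We write $W_j'$ and $F'$ for the corresponding quantities.

\emph{Step 2: a record of the changes.} Cut $(0,\ell t]$ at the ends of the periods and at the rings of the anchors. We call the resulting left-open intervals \emph{blocks}. A \emph{defect} is a ring of $N_i$ or $N'_i$ with $i\in J$, and a block is \emph{touched} if it contains a defect. For a given block, let $w$ and $w'$ be the words of signed indices read in it under $N$ and $N'$, leaving out the final anchor if there is one. These words contain no anchor, so their values $w(Z)$ and $w'(Z')$ can be computed from $(w,w',J,Z,R)$.

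The product from the beginning of a period up to any anchor is unchanged. Consequently,
\begin{align*}
(Z_i')^\sigma&=w'(Z')^{-1}\,w(Z)\,Z_i^\sigma &&\textrm{if the block ends with the anchor $i$, with sign $\sigma$;}\\
W_j'&=W_j\,w(Z)^{-1}\,w'(Z') &&\textrm{if the block ends the $j$-th period.}
\end{align*}
Moreover, $w(Z)=w'(Z')$ when the block is not touched. Define the \emph{record} $\rho$ to be the set $J$ together with, for each touched block, the words $w,w'$ and the label $(i,\sigma)$ or $j$. We have shown that
\begin{equation}\label{eq:record}
Z'=\Phi(Z,R,\rho)\qquad\textrm{and}\qquad W_j'=W_j\,g_j(Z,R,\rho)\quad(1\le j\le\ell),
\end{equation}
for some deterministic maps $\Phi$ and $g_j$, with values in $G^k$ and $G$ respectively.

Let $D$ be the number of defects, and let $M$ be the number of rings in touched blocks that are neither defects nor anchors. There are at most $D$ touched blocks. So $\rho$ can be written as a string of length at most $|J|+1+4D+2M$ over an alphabet of at most $4k$ symbols (signed indices, period numbers and a separator).

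\emph{Step 3: the record is short.} We claim that for a suitable constant $C_0$,
\begin{equation}\label{eq:short}
\PP\left(|J|+1+4D+2M>C_0\eta k\right)\ \le\ 4e^{-\eta k}.
\end{equation}
We have $\EE[e^{|J|+D}]=(1-\eta+\eta e^{1+2s(e-1)})^k\le e^{C_1\eta k}$. The number of anchors is binomial with mean $(1-\eta)se^{-s}k\ge2c_1k$, for some $c_1>0$. The total number of rings of $N$ is $\poi(sk)$. By Chernoff bounds, if $\eta_0$ is small enough then the following hold outside an event of probability $3e^{-\eta k}$:
\[
|J|+D\le(C_1+1)\eta k\le\frac{c_1k}{4},\qquad \#\{\textrm{anchors}\}\ge c_1k,\qquad\#\{\textrm{rings of }N\}\le3sk.
\]
Condition on $J$ and on the number of rings of each clock, and assume these inequalities. The chronological order of the rings is then uniform. Condition also on the ranks of the defects. From each defect in turn, reveal the rings to its left and then those to its right, one at a time, stopping in each direction at the first anchor or at the end of the time interval.

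This procedure reveals every ring counted by $M$, and it reveals at most $2D$ anchors. Each newly revealed ring is therefore an anchor with conditional probability at least
\[
\frac{c_1k-2D}{3sk}\ \ge\ q\ :=\ \frac{c_1}{6(\kappa+1)}.
\]
So for any integer $L$, the conditional probability that $M>L$ is at most $\PP(\bin(L,q)\le2D)$. Take $L=\lceil 8(C_1+1)\eta k/q\rceil$. Then $2D\le Lq/2$, and this probability is at most $e^{-Lq/8}\le e^{-\eta k}$. This proves \eqref{eq:short}.

\emph{Step 4: conclusion.} Let $\cR$ be the set of possible records of length at most $C_0\eta k$, so that $|\cR|\le k^{4C_0\eta k}$. Write $P_t^z$ for the heat kernel associated with $z\in G^k$. For $r\in\cR$, consider the following probability measures on $\cX^\ell$, which depend only on $(Z,R)$:
\[
Q(y):=\prod_{j=1}^\ell P_t^Z(o,y_j),\qquad
Q_r(y):=\prod_{j=1}^\ell P_t^{\Phi(Z,R,r)}\left(o,\,y_j\,g_j(Z,R,r)\right).
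\]
Given $(Z,R)$, the vector $Y=(oW_1,\ldots,oW_\ell)$ has law $Q$. By \eqref{eq:record}, we have $e^{F'-F}=Q_\rho(Y)/Q(Y)$ on the event $\{\rho\in\cR\}$. Hence
\[
\EE\left[e^{F'-F}\one\{\rho\in\cR\}\right]\ \le\ \sum_{r\in\cR}\EE\left[\frac{Q_r(Y)}{Q(Y)}\right]\ \le\ |\cR|.
\]
Choose $C$ so that $\Delta:=C\eta k\log k\ge\log|\cR|+\eta k$. Markov's inequality and \eqref{eq:short} give $\PP(F'-F>\Delta)\le5e^{-\eta k}$.

Let $\ell m$ be a median of $F$. We apply Lemma \ref{lm:rhc} to the pair of events $\{F\le\ell m\}$, $\{F>\ell m+\Delta\}$, and then to the pair $\{F<\ell m-\Delta\}$, $\{F\ge\ell m\}$. Since $5^{\eta/2}\le2$, we obtain
\begin{equation}\label{eq:tails}
\PP(F>\ell m+\Delta)\ \le\ 4e^{-\eta^2k/2}\qquad\textrm{and}\qquad\PP(F<\ell m-\Delta)\ \le\ 4e^{-\eta^2k/2}.
\end{equation}
Finally, set $u:=C\eta t\log k\ge\Delta/\ell$. If $Z$ is such that $\bP_o(f_t(o,X_t)>m+u)>\varepsilon$, then $\PP(F>\ell m+\Delta\mid Z)>\varepsilon^\ell$, because the $\ell$ summands are conditionally independent. By \eqref{eq:tails}, this happens with probability at most $4\varepsilon^{-\ell}e^{-\eta^2k/2}$. The lower tail is handled in the same way.
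\end{proof}

We come to the key step: after a short burn-in, concentration from a fixed starting point implies concentration from all of them. No rate is required in the hypothesis.

\begin{lemma}[From one starting point to all]\label{lm:all}
Consider a sequence along which $t\to\infty$, $t=O(k)$ and $\log n=O(k)$. Let $m$ and $u$ be deterministic numbers such that
\[
p\ :=\ \EE\left[\bP_o\left(|f_t(o,X_t)-m|>u\right)\right]\ \longrightarrow\ 0.
\]
Let $T\to\infty$ with $T\le t$. Then there is a deterministic $b\ll t$ such that
\[
\EE\left[\max_{x\in\cX}\bP_x\left(|f_t(X_T,X_{T+t})-m|>u+b\right)\right]\ \longrightarrow\ 0.
\]
\end{lemma}

\begin{proof}
Recall that $p$ does not depend on $o$. Define $\beta$, $\theta$ and $b$ by
\[
e^{-2\beta}:=\max(p,t^{-1/2}),\qquad\theta:=\beta^{-1/2},\qquad b:=18\theta t.
\]
Then $\beta\to\infty$ and $\beta\le\frac14\log t$. So $\theta\to0$, and eventually $\theta\le1/2$ and $\theta t\ge\sqrt t$.

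Run the clocks on $(0,T+t]$, and set $s:=(T+t)/k=O(1)$ and $W:=W_{(T,T+t]}$. A clock is \emph{silent} if it does not ring in $(0,T+t]$. Form the \emph{reserve} $I$ by retaining each silent index independently with probability $\theta$. Its size is dominated by $\bin(k,\theta)$, and $\theta k\to\infty$, so $\EE[|I|^2]=O(\theta^2k^2)$. For $J\subseteq[k]$, let $P_t^{(J)}$ be the heat kernel of the walk in which the clocks in $J$ are switched off. Define
\[
\psi(y):=f_t(y,yW)\qquad\textrm{and}\qquad\widetilde\psi(y):=\log\left(nP^{(I)}_t(y,yW)\right).
\]
The point of this definition is that $\widetilde\psi$ does not involve the generators in the reserve.

\emph{Step 1: removing the reserve changes little.} Fix $Z$. Let $Y\in\cX$ be any function of $I$, of the rings up to time $T$, and of independent randomness. We claim that
\begin{equation}\label{eq:reserve}
\PP\left(|\psi(Y)-\widetilde\psi(Y)|>9\theta t\ \Big|\ Z\right)\ =\ O(t^{-1/2}),
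\end{equation}
uniformly in $Z$ and in the choice of $Y$.

In one direction, $P_t\ge e^{-t|J|/k}P_t^{(J)}$ entrywise, so $\widetilde\psi-\psi\le t|I|/k$. By Chebyshev's inequality, this exceeds $9\theta t$ with probability at most $1/(\theta k)=O(t^{-1/2})$.

In the other direction, let $V$ be the number of non-silent clocks. It is dominated by $\poi(2t)$, so $\PP(V>4t)=O(1/t)$. On the event $\{V\le4t\}$, we have
\begin{align*}
\PP(I=J\mid N)\ &=\ \theta^{|J|}(1-\theta)^{k-V-|J|}\,\one\{J\textrm{ is silent}\}\\
&\le\ e^{8\theta t}\,\theta^{|J|}(1-\theta)^{k-|J|}\,\one\{J\textrm{ is silent}\}.
\end{align*}
Let $Y_J$ denote the value of $Y$ when $I$ is replaced by $J$. Conditionally on $J$ being silent and on $Y_J=y$, the point $z=yW$ has law $P_t^{(J)}(y,\cdot)$. It thus satisfies $P_t^{(J)}(y,z)<e^{-9\theta t}P_t(y,z)$ with probability at most $e^{-9\theta t}$. Summing over $J$ gives
\[
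\PP\left(\psi(Y)-\widetilde\psi(Y)>9\theta t,\ V\le4t\ \Big|\ Z\right)\ \le\ e^{-\theta t},
\]
and \eqref{eq:reserve} follows.

\emph{Step 2: the reserve avoids the bad set.} Let
\[
B\ :=\ \left\{y\in\cX\colon|\widetilde\psi(y)-m|>u+9\theta t\right\}.
\]
Applying \eqref{eq:reserve} to each deterministic point gives $\EE[\pi(B)]\le p+O(t^{-1/2})=O(e^{-2\beta})$. By the Cauchy--Schwarz inequality, $\EE[|I|\pi(B)]=O(\theta ke^{-\beta})$.

Let $\tau$ be uniform on $(0,T]$ and $\sigma$ uniform on $\Sigma$, independently of everything else. For $x\in\cX$ and a silent index $i$, set
\[
y_{x,i}\ :=\ x\,W_{(0,\tau]}\,Z_i^\sigma\,W_{(\tau,T]}.
\]
This is where the walk from $x$ would be at time $T$ if the clock $i$ had rung once, at time $\tau$.

Condition on $N,I,\tau,\sigma$ and $(Z_i)_{i\notin I}$. This determines $B$. For each $x$, the points $(y_{x,i})_{i\in I}$ are conditionally independent and uniform on $\cX$. So the count $H_x:=\#\{i\in I\colon y_{x,i}\in B\}$ is conditionally $\bin(|I|,\pi(B))$, and the conditional expectation of $\sum_xe^{\beta H_x}$ is at most $n\exp(e^\beta|I|\pi(B))$. Jensen's inequality then yields
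\begin{equation}\label{eq:sampler}
\frac1{\theta k}\,\EE\left[\max_{x\in\cX}H_x\right]\ \le\ \frac{\log n+e^\beta\,\EE[|I|\pi(B)]}{\beta\theta k}\ =\ O\left(\frac1{\beta\theta}\right)\ \longrightarrow\ 0.
\end{equation}

\emph{Step 3: the walk behaves as if it used the reserve.} Let $S$ be the number of clocks that ring exactly once in $(0,T+t]$, and do so before time $T$. This is a binomial variable with mean $Te^{-s}\to\infty$, so $\EE\left|1-S/\EE[S]\right|\to0$. The event that we wish to control is
\[
E_x\ :=\ \left\{|\psi(xW_{(0,T]})-m|>u+b\right\}.
\]
A given clock is silent with probability $e^{-s}$. It contributes to $S$ with probability $\frac Tke^{-s}$, in which case its ring is distributed as $(\tau,\sigma)$. Since the clocks are independent, we obtain the following instance of Mecke's formula:
\begin{align*}
\EE\left[S\one_{E_x}\mid Z\right]\ &=\ \frac Tk\,\EE\Big[\sum_{i\textrm{ silent}}\one\{|\psi(y_{x,i})-m|>u+b\}\ \Big|\ Z\Big]\\
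&=\ \frac T{\theta k}\,\EE\Big[\sum_{i\in I}\one\{|\psi(y_{x,i})-m|>u+b\}\ \Big|\ Z\Big].
\end{align*}
The last sum is at most $H_x+H_x'$, where $H'_x:=\#\{i\in I\colon|\psi(y_{x,i})-\widetilde\psi(y_{x,i})|>9\theta t\}$. Therefore,
\[
\PP(E_x\mid Z)\ \le\ \EE\left|1-\frac S{\EE[S]}\right|+\frac{e^s}{\theta k}\,\EE\left[\max_{x'\in\cX}H_{x'}\,\Big|\,Z\right]+\frac{e^s}{\theta k}\,\EE\left[H_x'\mid Z\right].
\]
The first two terms do not depend on $x$, and their expectations vanish by the above and by \eqref{eq:sampler}. For the third, apply \eqref{eq:reserve} to $Y=y_{x,i}$ with $i$ uniform in $I$ (and $Y=x$ if $I$ is empty). The Cauchy--Schwarz inequality gives $\EE[H_x'\mid Z]=O(\theta kt^{-1/4})$, uniformly in $x$ and $Z$. This completes the proof.
\end{proof}

It remains to assemble the pieces.

\begin{proof}[Proof of Theorem \ref{th:main}]
By monotonicity, we may assume that $\varepsilon<1/2$. Let $t$ be either $\ts$ or $(1-\varepsilon)\ts$. By Lemma \ref{lm:ts}, we have $t\to\infty$ and $t=O(k)$. Apply Lemma \ref{lm:conc} with $\eta=t^{-2/5}$ and with $1/t$ in the role of $\varepsilon$. The resulting bound is
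\[
8\exp\left(\left\lceil\frac kt\right\rceil\log t-\frac kt\cdot\frac{t^{1/5}}2\right)\ \longrightarrow\ 0.
\]
So the hypothesis of Lemma \ref{lm:all} holds with $u=Ct^{3/5}\log k$. We apply that lemma with $T=t^{1/4}$. The hypothesis of Lemma \ref{lm:dichotomy} then holds for all $x$ simultaneously, with $u+b$ in place of $u$, and with an error that tends to $0$ in probability. Set
\[
j:=\lceil\sqrt t\,\rceil,\qquad v:=u+b+2j\log(2k+1),\qquad h:=\frac{4v}\gamma+\sqrt t.
\]
Since $\log k=O(\gamma t^{1/3})$ and $\gamma$ is bounded away from $0$, we have $v\ll\gamma t$, and hence $T+h\ll t$. There are two possibilities.
\begin{itemize}
\item Along a subsequence where $m\ge v$, the bound \eqref{eq:far} gives $\min_xd_x(t)\to1$ in probability.
\item Along a subsequence where $m<v$, the bound \eqref{eq:close} and Lemma \ref{lm:gap} give $\max_xd_x(T+t+h)\to0$ in probability.
\end{itemize}
Now recall that $\EE[d_x(\ts)]=1/2$. This excludes the first possibility when $t=\ts$, and the second when $t=(1-\varepsilon)\ts$. The continuous-time statement follows.

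We pass to discrete time, and write $\widehat d_x(j):=\dtv(K^j(x,\cdot),\pi)$. By convexity and monotonicity, $d_x(t)\le\widehat d_x(j)+\PP(\poi(t)<j)$. Taking $t=(1-\varepsilon/2)\ts$ and $j=\lfloor(1-\varepsilon)\ts\rfloor$ gives the lower bound.

For the upper bound, take $t=(1+\varepsilon/4)\ts$ and $j=\lfloor(1+\varepsilon/2)\ts\rfloor$. Given $x$, let $A$ be the set of $y$ such that $nK^i(x,y)>j^2$ for some $0\le i\le j$. Then $\pi(A)\le(j+1)/j^2$, so
\[
\PP(\poi(t)\le j)\,\min_{i\le j}K^i(x,A)\ \le\ P_t(x,A)\ \le\ d_x(t)+\frac{j+1}{j^2}.
\]
Apply Lemma \ref{lm:smooth} to $K^i(x,\cdot)$ for a minimizing $i$, with $\nu$ its restriction to $\cX\setminus A$. This gives
\[
\widehat d_x\left(\lfloor(1+\varepsilon)\ts\rfloor\right)\ \le\ \frac{d_x(t)+(j+1)/j^2}{\PP(\poi(t)\le j)}+j\,\lambda^{\lfloor\varepsilon\ts/2\rfloor},
\]
which tends to $0$ in probability, uniformly in $x$.
\end{proof}

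\begin{proof}[Proof of Corollary \ref{co:double}]
The support of $K^j(o,\cdot)$ has size at most $(2k)^j$, so Theorem \ref{th:main} gives $\ts\ge(1-o(1))\log n/\log k$. For the converse we use a second-moment argument, in the spirit of \cite{DH,R}. Fix $\varepsilon\in(0,1)$ and let $j=\lceil(1+\varepsilon)\log n/\log k\rceil$. Call a word of length $j$ \emph{good} if at least $(1-\varepsilon/4)j$ indices occur in it exactly once. Since $j\ll k$, a uniform word is good with probability $1-o(1)$.

Let $w,w'$ be good words whose index sequences have no common subsequence of length at least $(1-\varepsilon/2)j$. We claim that
\begin{equation}\label{eq:collision}
\PP\left(o\,w(Z)=o\,w'(Z)\right)\ \le\ 3/n.
\end{equation}
If some index occurs once in $w$ and never in $w'$, this probability is $1/n$. Otherwise, at least $(1-\varepsilon/2)j$ indices occur exactly once in each word. So there are two of them, $i$ and $i'$, such that $i$ precedes $i'$ in $w$ and follows it in $w'$. Let $x$ and $x'$ be the positions of the two walks just before they use $i$. Only $x'$ depends on $Z_{i'}$, and it is uniform given the other generators. Hence $\PP(x=x')=1/n$.

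Now condition on all generators except $Z_i$. A collision means that $xZ_i^{\sigma}g=x'Z_i^{\sigma'}$, for some known $g\in G$ and signs $\sigma,\sigma'$. If $\sigma=\sigma'$ and $x\ne x'$, this has probability at most $1/(n-1)$, by double transitivity. If $\sigma=-\sigma'$, it requires $xZ_i^\sigma=y$ and $(yg)Z_i^\sigma=x'$ for some $y$. The value of $y$ with $yg=x$ contributes at most $1/n$, and each other value at most $1/(n(n-1))$. This proves \eqref{eq:collision} in both cases.

Two independent uniform words have a common subsequence of the excluded length with probability at most $4^jk^{-(1-\varepsilon/2)j}$, which is less than $1/n$ for large $n$. So the contribution $\mu$ of good words to $K^j(o,\cdot)$ satisfies $\EE[n\sum_y\mu(y)^2]\le4$. In particular, the expected $\mu$-mass of $\{y\colon n\mu(y)>j\}$ is at most $4/j$. By Lemmas \ref{lm:gap} and \ref{lm:smooth}, $\widehat d_o(j+\lceil\sqrt j\,\rceil)\to0$ in probability. Theorem \ref{th:main} now gives $\ts\le(1+o(1))j$, and $\varepsilon$ was arbitrary.
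\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rare}]
Conditions A1--A2 hold for large $n$, and Lemma \ref{lm:ts} gives $\log^2k\ll\ts\le k$. Let $t$ be $\ts$ or $(1-\varepsilon)\ts$. Apply Lemma \ref{lm:conc} with $\kappa=1$, with $\eta=\varepsilon/(20C\log k)$, and with $\varepsilon/8$ in the role of $\varepsilon$. Note that $\lceil k/t\rceil\ll\eta^2k$. Also, $\PP(\lambda>1/2)\le2ne^{-k/8}$ by Lemma \ref{lm:gap}. For large $n$, outside an event of probability $e^{-\eta^2k/4}$, we thus have
\[
\lambda\le\frac12\qquad\textrm{and}\qquad\bP_o\left(|f_t(o,X_t)-m|>u\right)\le\frac\varepsilon4,\qquad\textrm{where }u=\frac{\varepsilon t}{20}.
\]
On this event, we use Lemma \ref{lm:dichotomy} with $T=j=0$ and $h=\varepsilon\ts$. For large $n$, it gives $d_o(t)\ge1-\varepsilon/2$ if $m\ge2u$, and $d_o(t+\varepsilon\ts)\le\varepsilon/2$ if $m<2u$. As before, the identity $\EE[d_o(\ts)]=1/2$ forces the first case when $t=(1-\varepsilon)\ts$ and the second when $t=\ts$. So \eqref{eq:sharp} fails with probability at most $2e^{-\eta^2k/4}$, as required.
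\end{proof}

\begin{proof}[Proof of Corollary \ref{co:all}]
A transitive action with a marked point is determined, up to isomorphism, by the stabilizer of that point. Each subgroup of $G$ is generated by at most $\log_2|G|$ elements, so there are $\exp(O(\log^2|G|))$ subgroups. Among those whose index $n$ satisfies $\log n\ge(\log k)^4$, choose the one for which \eqref{eq:sharp} is most likely to fail, and apply Theorem \ref{th:rare} to it. Since $k/\log^2k\gg\log^2|G|$, a union bound concludes the proof.
\end{proof}

\end{document}
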